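\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title{Global Yang--Mills--Dirac fields in planar domains\\ with bag boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a Dirac field coupled to a Yang--Mills field with compact gauge group, both confined to a bounded smooth planar domain by the MIT bag boundary conditions. We prove that smooth compatible initial data of any size generate a smooth solution for all times, with at most doubly exponential growth. The Maxwell--Dirac system is included as a special case.
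\end{abstract}

\section{Introduction}

This paper is concerned with the long-time existence problem for the classical field equations of the bag model in two space dimensions.

Let $\Omega\subset\R^2$ be a bounded smooth domain, with outer normal $\nu$ and positively oriented unit tangent $\tau$. Let $G$ be a compact Lie group, $\g$ its Lie algebra with an invariant scalar product, and $V$ a finite dimensional unitary representation of $G$. The unknowns are a $\g$-valued connection $(A_0,A_1,A_2)$ and a spinor $\psi$ with values in $\mathbb C^2\otimes V$. With $\partial_0=\partial_t$ we put
\[
D_\mu=\partial_\mu+A_\mu,\qquad F_{\mu\mu'}=[D_\mu,D_{\mu'}],\qquad E_j=F_{0j},\qquad B=F_{12},
\]
and $D=(D_1,D_2)$. We use the real matrices
\[
\alpha_0=\mathrm{Id},\qquad \alpha_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \alpha_2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad \beta=\alpha_1\alpha_2,
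\]
write $\alpha=(\alpha_1,\alpha_2)$, and define the current by $\langle J_\mu,Y\rangle=\langle\psi,i\alpha_\mu Y\psi\rangle$ for $Y\in\g$. The Yang--Mills--Dirac system with mass $M\in\R$ reads
\begin{equation}\label{ymd}
\left\{\begin{array}{l}
D_0\psi+\alpha\cdot D\psi+M\beta\psi=0,\\
D_0E_1=-D_2B+J_1,\qquad D_0E_2=D_1B+J_2,\\
D_1E_1+D_2E_2=\varrho-J_0 ,
\end{array}\right.
\end{equation}
and the \emph{bag boundary conditions} are
\begin{equation}\label{bc}
\nu\cdot E=0,\qquad B=0,\qquad (\alpha\cdot\tau)\psi=\psi\qquad\text{on }\partial\Omega .
\end{equation}
The first two conditions are the natural ones for the Yang--Mills action. The third prevents any current from crossing the boundary. The usual model has $\varrho=0$. We allow a static background charge $\varrho$, that is $D_0\varrho=0$, because for a single abelian charge the Gauss law and $\nu\cdot E=0$ would otherwise force $\psi=0$.

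The conditions \eqref{bc} were introduced in \cite{MIT} to describe the confinement of quarks. In the plane the condition on $\psi$ is also known as the infinite mass condition, see \cite{BM}. The conserved energy of \eqref{ymd} has no sign. The only obvious coercive conserved quantity is the charge $\int_\Omega|\psi|^2$, and it gives no direct control of the gauge field.

For Yang--Mills fields coupled to scalar fields the energy is positive, and global existence on the whole space goes back to \cite{GV} in two and to \cite{EM} in three space dimensions. With spinors, small data results in three dimensions are found in \cite{CBC} and low regularity local results in \cite{Pecher}. For large data, Chadam \cite{Chadam} treated the Maxwell--Dirac system on the line. Gr\"unrock and Pecher \cite{GP} proved global existence for the Dirac--Klein--Gordon system on $\R^2$, and D'Ancona and Selberg \cite{DS} did so for the Maxwell--Dirac system on $\R^2$. The latter is the result closest to ours. Dirac equations with a Yukawa potential on compact manifolds were recently studied in \cite{CM}. For the bag problem, Schwarz and \'Sniatycki \cite{SS} proved existence and uniqueness locally in time in three space dimensions. To our knowledge no global result for large data is available in a bounded planar domain, even when $G$ is abelian.

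We show that no singularity forms.

\begin{teo}\label{main}
Let $\varrho\in C^\infty(\bar\Omega,\g)$. Let initial data for $(A_1,A_2)$, $E$ and $\psi$ be given which are smooth on $\bar\Omega$ and satisfy the last equation in \eqref{ymd}, the conditions \eqref{bc}, and the compatibility conditions of Appendix~\ref{AppLoc}. Then \eqref{ymd}, \eqref{bc} has a unique smooth solution on $[0,\infty)\times\bar\Omega$ with these data and with $A_0=0$. Moreover
\[
\sup_\Omega\big(|E(t)|+|B(t)|+|\psi(t)|\big)\le \exp(C_0e^{Ct}),
\]
where $C$ depends only on $\Omega$, $G$, $V$, $M$, $\|\varrho\|_{L^\infty}$ and the charge, and $C_0$ depends also on the data.
\end{teo}

There is no assumption of smallness, symmetry or convexity.

Let us describe the proof. The argument of \cite{DS} follows the electromagnetic field in a Sobolev space of negative order on $\R^2$, and it uses that the free Maxwell evolution preserves such norms. This is lost for a non-abelian group. A curved boundary causes a second difficulty, since it reflects and refocuses waves.

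We estimate the covariant time derivatives $D_0^j\psi$ and $D_0^jF$, $j\le2$. They satisfy the same boundary conditions as the solution, and space derivatives are recovered from the equations. This device is classical for hyperbolic boundary problems \cite{RM}; see also \cite{PTV}. In covariant form it is used for elastic flows in \cite{Lin} and \cite{DP}. In \cite{DP} a boundary term is moreover reduced in order by differentiating the natural boundary condition, and we do likewise in Lemma~\ref{bdry}.

When the fields are large we dilate by a factor $1/\e$, chosen so that a weighted sum $\cE$ of the squared norms becomes small. Then the main part of $\frac{d}{dt}\cE$ has the form
\begin{equation}\label{cubic0}
\e\int\Lambda(u_1,u_2,u_3)\,dx,
\end{equation}
where $\Lambda$ is a null form of the kind found in \cite{DFS}. Sobolev inequalities bound the integral only by about $1/\e$. We show that it is a time derivative up to an error $O(\log(1/\e))$. The scale then cannot double in a time shorter than $c/\log(1/\e)$, and these times have a divergent sum. This last step is the scheme of \cite{CHT} in the logarithmic form of \cite{DS}.

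To treat \eqref{cubic0} we add cubic and quartic corrections to $\cE$, in the tradition of normal forms \cite{Shatah} and modified energies \cite{HITW}. We reflect across the boundary as in \cite{BSS}, which leaves a speed of light that is only Lipschitz. Neither this coefficient nor the connection is a perturbation on the long time intervals involved. The main point is that both almost commute with the cubic correction. No Strichartz estimate is used.

In Section~\ref{S2} we rewrite and rescale the equations and choose local coordinates and gauges. Section~\ref{S3} collects multilinear inequalities, and in Section~\ref{S4} we construct the corrections. Theorem~\ref{main} is proved in Section~\ref{S5}. Short-time existence and the construction of the gauges are deferred to the Appendix.

\section{Preliminaries and geometrical Lemmas}\label{S2}

\subsection{Notation and a first order system}

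We write $\|\cdot\|$ for the spatial $L^2$-norm and $\|\cdot\|_p$ for the $L^p$-norm. Further, $\langle\xi\rangle=1+|\xi|$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\cD=\alpha\cdot\nabla$. Constants in $\lesssim$ and $O(\cdot)$ have the same dependencies as $C$ in Theorem~\ref{main}.

The curvature is itself a Dirac field. To see this, introduce the $\g$-valued matrix
\[
X=\alpha\cdot E-\beta B,\qquad\text{and set}\qquad U=(\psi,X).
\]
We regard $V$ as a real vector space and $X$ as the pair of its columns. Then $U$ takes values in $\R^2\otimes Z$ with $Z=V\oplus\g\oplus\g$. The matrices $\alpha_j,\beta$ act on the first factor and $G$ acts on the second. By the \emph{components} of $U$ we mean the $\R^2$-valued functions obtained from an orthonormal basis of $Z$. For $O\in O(2)$ put $O*U=(O\psi,OXO^T)$. Then \eqref{bc} says exactly that
\begin{equation}\label{bcU}
(\alpha\cdot\tau)*U=U\qquad\text{on the boundary.}
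\end{equation}
If a field satisfies \eqref{bcU}, so do all its derivatives with respect to $D_0$.

A trilinear form $\Lambda$ on $\R^2$ is called \emph{null} if $\Lambda(z,z,z)=0$ for all $z\in\R^2$. A bilinear map $\Gamma:\R^2\times\R^2\to\R^2$ is null if $z\cdot\Gamma(z,z)=0$ for all $z$. A form or a map on $\R^2\otimes Z$ is null if all its components are.

\begin{lemma}\label{system}
Let $\cL_A=D_0+\alpha\cdot D$. For a solution of \eqref{ymd} and any field $u$ with values in $\R^2\otimes Z$,
\[
\cL_AU=\Gamma_1(U,U)+(-M\beta\psi,\varrho\,\mathrm{Id}),\qquad \cL_AD_0u=D_0\cL_Au+\Gamma_2(u,U).
\]
Here $\Gamma_1,\Gamma_2$ are constant null bilinear maps, equivariant under $G$ and $O(2)$. The map $\Gamma_1$ is symmetric, depends only on the $\psi$-parts of its arguments, and has vanishing $\psi$-part.
\end{lemma}

\begin{proof}
Since $\alpha_1\beta=\alpha_2$ and $\alpha_2\beta=-\alpha_1$,
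\begin{align*}
\cL_AX={}&\alpha_1(D_0E_1+D_2B)+\alpha_2(D_0E_2-D_1B)+(D_1E_1+D_2E_2)\\
&+\beta(D_1E_2-D_2E_1-D_0B).
\end{align*}
The last bracket vanishes by the Bianchi identity, so $\cL_AX=\alpha\cdot J-J_0+\varrho$. In components, $\alpha\cdot J-J_0$ is a linear combination of the matrices
\[
\sum_{j=1}^2(z\cdot\alpha_jw)\alpha_j-(z\cdot w)\mathrm{Id}=zw^T+wz^T-2(z\cdot w)\mathrm{Id},
\]
where $z,w$ are components of $\psi$. For $w=z$ the columns are orthogonal to $z$. This gives $\Gamma_1$.

Next, $\cL_AD_0u-D_0\cL_Au=-(\alpha\cdot E)u$. As $X$ is traceless we may take
\[
\Gamma_2(u,U)=-\big(\tfrac12(X+X^T)-(\operatorname{tr}X)\,\mathrm{Id}\big)u .
\]
If the matrix $X$ is replaced by $zw^T$, the bracket becomes a matrix $S$ with $z\cdot Sz=0$. Hence $\Gamma_2$ is null. The equivariance is visible from the formulas.
\end{proof}

\subsection{Rescaling and the boundary terms}

For small $\e>0$ we put
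\[
\ell=\sqrt{\log(1/\e)},\qquad N=\e^{-8},
\]
and
\[
\cE_\e=\e^2\|X\|^2+\e^4\|D_0\psi\|^2+\e^6\|D_0X\|^2+\e^{10}\|D_0^2\psi\|^2+\e^{14}\|D_0^2X\|^2 .
\]
In the rest of this section we consider a smooth solution with
\begin{equation}\label{hyp}
\cE_\e\le\delta\qquad\text{on }[t_0,t_0+\e T].
\end{equation}
The constant $\delta\le1$ is fixed after Lemma~\ref{coulomb}, and no constant will depend on $T$.

We pass to $[0,T]\times\Omega_\e$, where $\Omega_\e=\e^{-1}\Omega$, by pulling back the connection under $(t,x)\mapsto(t_0+\e t,\e x)$. We keep the letters $A,D,F,E,B$ for the rescaled objects and define
\[
U_0=(\e\psi,\e^2X)(t_0+\e t,\e x),\qquad U_j=(\psi_j,X_j)=(\e D_0)^jU_0 .
\]
Then $\|\psi_0\|^2$ is the charge, $X_0=\alpha\cdot E-\beta B$, and
\begin{equation}\label{En}
\cE_\e=\|X_0\|^2+\|U_1\|^2+\e^2\|\psi_2\|^2+\e^4\|X_2\|^2 .
\end{equation}
By Lemma~\ref{system},
\begin{align}
\cL_AU_0&=\e\Gamma_1(U_0,U_0)+R_0,\label{e0}\\
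\cL_AU_1&=2\e\Gamma_1(U_1,U_0)+\e\Gamma_2(U_0,U_0)+R_1,\label{e1}\\
\cL_AU_2&=2\e\Gamma_1(U_2,U_0)+2\e\Gamma_1(U_1,U_1)+2\e\Gamma_2(U_1,U_0)+\e\Gamma_2(U_0,U_1)+R_2.\label{e2}
\end{align}
Here $R_j=(-\e M\beta\psi_j,0)$, with $(0,\e^3\varrho\,\mathrm{Id})$ added when $j=0$. Note that $\langle U_j,R_j\rangle=0$.

Since $|\nabla|u||\le|Du|$, the Ladyzhenskaya and trace inequalities give, uniformly in $\e$,
\begin{equation}\label{GN}
\|u\|_4^2+\|u\|^2_{L^2(\partial\Omega_\e)}\lesssim\|u\|\,(\|u\|+\|Du\|).
\end{equation}

\begin{lemma}[The boundary terms]\label{bdry}
If $u$ is smooth and satisfies \eqref{bcU}, then
\begin{equation}\label{ibp}
\frac12\frac{d}{dt}\|u\|^2=\int_{\Omega_\e}\langle u,\cL_Au\rangle\,dx,\qquad \|Du\|\lesssim\|\alpha\cdot Du\|+\|u\| .
\end{equation}
In particular the charge is conserved and
\begin{equation}\label{H1}
\|DU_0\|\lesssim\e^{-1},\qquad\|D\psi_1\|\lesssim\e^{-2},\qquad\|DU_1\|\lesssim\e^{-3}.
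\end{equation}
\end{lemma}

\begin{proof}
The orthogonal involution $S=(\alpha\cdot\tau)*$ anticommutes with $\alpha\cdot\nu$ and with $\beta$. Hence $\langle u,(\alpha\cdot\nu)u\rangle=0$ on the boundary, which gives the first claim. For the second we integrate
\[
|\alpha\cdot Du|^2=|Du|^2+\partial_1\langle u,\beta D_2u\rangle-\partial_2\langle u,\beta D_1u\rangle-\langle u,\beta Bu\rangle .
\]
The boundary integrand is $\langle u,\beta D_\tau u\rangle$. Differentiating $u=Su$ along the boundary we find
\[
2\langle u,\beta D_\tau u\rangle=\langle u,\beta(\partial_\tau S)u\rangle=O(\e|u|^2),
\]
so this term contains no derivative of $u$. Now use \eqref{GN} and $\|B\|\le1$.

To obtain \eqref{H1}, apply the estimate successively to $\psi_0$, $X_0$, $\psi_1$ and $X_1$. In each case $\alpha\cdot DU_j=\cL_AU_j-\e^{-1}U_{j+1}$, and the quadratic terms in \eqref{e0}, \eqref{e1} are bounded by \eqref{GN} and the preceding cases.
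\end{proof}

\subsection{Charts and gauges}

By the Riemann mapping theorem and its boundary regularity, every boundary point of $\Omega$ has a conformal chart $\Phi$, defined on a half disc in $\{y_2\ge0\}$ and smooth up to the boundary. We cover $\bar\Omega$ by finitely many such charts and by interior discs, on which $\Phi$ is the identity. On $\Omega_\e$ we use the charts $y\mapsto\e^{-1}\Phi(\e y)$.

The differential of such a chart is $c^{-1}$ times a rotation $\mathcal R$. Let $O$ be the rotation by half the angle, so that $O(\alpha\cdot v)O^T=\alpha\cdot\mathcal Rv$. We have $c\sim1$, and all derivatives of $c$ and $O$ are $O(\e)$. We pull back the connection and replace $U_j$ by $O^T*U_j$, without changing the notation. By equivariance, \eqref{e0} and \eqref{e1} keep their form with
\begin{equation}\label{chart}
\cL_A=D_0+c\,\alpha\cdot D,\qquad |R_j|\lesssim\e|U_j|+\e^3 .
\end{equation}
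Reading $E$ and $B$ off from the new $X_0$, and using the conformal covariance of the Gauss law, we have
\begin{equation}\label{chartF}
F_{0j}=c^{-1}E_j,\qquad F_{12}=c^{-2}B,\qquad|D_1F_{01}+D_2F_{02}|\lesssim\e|U_0|^2+\e^3 .
\end{equation}

In a boundary chart, \eqref{bcU} becomes $\alpha_1*U_j=U_j$ on $\{y_2=0\}$. We choose a smooth gauge with $A_2=0$, extend $A_0$, $A_1$ and $c$ evenly in $y_2$, and set
\[
U_j(y_1,-y_2)=\alpha_1*U_j(y_1,y_2).
\]
The extensions are Lipschitz in $y$ and smooth in $t$. Again by equivariance, the equations \eqref{e0}, \eqref{e1}, \eqref{chart}, \eqref{chartF} hold on the doubled chart.

Let $\DD_j=\DD_j(p)$ be the disc of radius $j$ about $p\in\mathbb Z^2$. We consider the $O(\e^{-2})$ points $p$ for which $\DD_{10}(p)$ lies in a given (doubled) chart. With norms taken over $\DD_{10}(p)$, put
\begin{equation}\label{rp}
r_p=\e+\|U_0\|+\|U_1\|+\e\|DU_0\|+\e^3\|DU_1\|,\qquad\text{so that}\quad\sum_pr_p(t)^2\lesssim1
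\end{equation}
by \eqref{H1}. On each disc we use its own gauge. From now on $A=(A_1,A_2)$ denotes the spatial part of the connection.

\begin{lemma}\label{coulomb}
There is $\delta_0=\delta_0(G)>0$ with the following property. If a connection of class $C^\infty([0,T];W^{1,\infty}(\DD_{10}))$ satisfies $\|F(t)\|\le\delta_0$ for all $t$, then after a gauge transformation of class $C^\infty([0,T];H^2(\DD_{10}))$ we have
\[
\dv A=0,\qquad\|A\|_{H^1}+\|A_0\|_{H^1}+\|\partial_tA\|\lesssim1\qquad\text{on }\DD_{10}.
\]
\end{lemma}

\begin{proof}
This is a consequence of Uhlenbeck's theorem, see Appendix~\ref{AppG}.
\end{proof}

We fix $\delta$ so that \eqref{hyp} implies the hypothesis of Lemma~\ref{coulomb} in all discs. Let $\zeta_j$ be a cut-off function equal to $1$ on $\DD_j$ and supported in $\DD_{j+1}$.

\begin{lemma}\label{local}
In the gauge of Lemma~\ref{coulomb} we have $\e\|\nabla U_0\|+\e^3\|\nabla U_1\|\lesssim r_p$ on $\DD_{10}$, and
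\begin{equation}\label{sup}
\|A\|_\infty+\|A_0\|_{H^2}+\e\|U_0\|_\infty\lesssim\ell\qquad\text{on }\DD_8 .
\end{equation}
Moreover $A$ coincides on $\DD_5$ with a field of the form
\begin{equation}\label{a}
a=\nabla^\perp(1-\Delta)^{-1}\big(b-\zeta_5c^{-2}B\big),\qquad\|b\|\lesssim1,\quad\|\nabla_{t,y}b\|\lesssim\ell .
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from $\|Au\|\le\|A\|_4\|u\|_4\lesssim\|u\|+\|Du\|$. We next use the inequality of \cite{BW}: if $\|f\|_{H^1}\lesssim1$ on a disc, then
\[
\|f\|_\infty\lesssim\sqrt{\log(2+\|f\|_{W^{1,4}})} .
\]
Both $\curl A=F_{12}-[A_1,A_2]$ and $c\,\cD U_0=\cL_AU_0-\e^{-1}U_1-c(\alpha\cdot A)U_0$ are $O(\e^{-4})$ in $L^4(\DD_{10})$. Interior elliptic estimates therefore bound $A$ and $\e U_0$ in $W^{1,4}(\DD_9)$ by a power of $1/\e$. Hence they are $O(\ell)$ in $L^\infty(\DD_9)$.

Taking the divergence of $F_{0j}=\partial_tA_j-\partial_jA_0+[A_0,A_j]$ and using \eqref{chartF} we get
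\[
|\Delta A_0|\lesssim|A|\,(|F|+|\nabla A_0|)+\e|U_0|^2+\e^3 .
\]
This is $O(\ell)$ in $L^2(\DD_9)$, and \eqref{sup} follows.

Finally write $A=\nabla^\perp h$ with $h$ of mean zero, and set $a=\nabla^\perp(\zeta_5h)$. Then \eqref{a} holds with
$b=\zeta_5[A_1,A_2]+\zeta_5h-2\nabla\zeta_5\cdot\nabla h-h\Delta\zeta_5$.
\end{proof}

\section{Multilinear inequalities}\label{S3}

In this section and the next, all functions are defined on $\R^2$, the fields $u_j$ take values in $\mathbb C^2$, and the gauge group plays no role. Null forms are extended complex multilinearly.

A \emph{symbol} $\sigma$ assigns a linear form on $(\mathbb C^2)^{\otimes d}$ to each $\xi=(\xi_1,\dots,\xi_d)$ with $\sum\xi_j=0$. We put
\[
T_\sigma(u_1,\dots,u_d)=\int_{\sum\xi_j=0}\sigma(\xi)\big[\hat u_1(\xi_1)\otimes\dots\otimes\hat u_d(\xi_d)\big],
\]
normalised so that a constant symbol $\Lambda$ gives $\int\Lambda(u_1,\dots,u_d)\,dy$. Following \cite{Tao}, let $\|\sigma\|_*$ be the best constant in
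\[
\int_{\sum\xi_j=0}|\sigma|\prod_jf_j(\xi_j)\le\|\sigma\|_*\prod_j\|f_j\|,\qquad f_j\ge0 .
\]
We use this norm for scalar functions of $\xi$ as well. Let $\HH_j$ be $\alpha\cdot\xi_j$ acting on the $j$-th factor, and let $\HH=\sum\HH_j$. Then
\begin{equation}\label{sumD}
\sum_jT_\sigma(\dots,\cD u_j,\dots)=T_{i\sigma\HH}(u_1,\dots,u_d).
\end{equation}

For a unit vector $v$, the matrix $\Pi(v)=\frac12(\mathrm{Id}+\alpha\cdot v)$ is a real orthogonal projection of rank one, and
\begin{equation}\label{PiPi}
\Pi(v)(\alpha\cdot a)\Pi(v)=(a\cdot v)\Pi(v)\qquad\text{for }a\in\mathbb C^2 .
\end{equation}
Given signs $s=(s_1,\dots,s_d)$ we set $k_j=s_j|\xi_j|$ and $v_j=\xi_j/k_j$, and
\[
H=H_s=\sum_jk_j,\qquad\Pi_s=\Pi(v_1)\otimes\dots\otimes\Pi(v_d),\qquad\Theta=\max_{i,j}|v_i-v_j|,\qquad\xi_{\min}=\min_j|\xi_j| .
\]
Thus $\HH=\sum_sH_s\Pi_s$, and $v_j=\nabla_{\xi_j}k_j$ is the velocity of the $j$-th wave. A null form vanishes on three waves of equal velocity. Hence
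\begin{equation}\label{null}
|\Lambda\Pi_s|\lesssim\Theta\qquad\text{if $\Lambda$ is null.}
\end{equation}

\begin{lemma}\label{three}
Let $d=3$ and fix the signs. If $\{i,j,l\}=\{1,2,3\}$, then
\begin{equation}\label{res}
k_ik_j|v_i-v_j|^2=H(H-2k_l),\qquad\min(|\xi_i|,|\xi_j|)\,|v_i-v_j|^2\le4|H| .
\end{equation}
Moreover, for positive $n,\theta,K,\lambda$,
\begin{align}
\big\|\mathbf 1_{\{\xi_{\min}\le n,\ \Theta\le\theta\}}\big\|_*&\lesssim n\theta^{1/2},\label{bern}\\
\Big\|\mathbf 1_{\{\xi_{\min}\le K\}}\frac{\lambda\Theta}{\lambda+|H|}\Big\|_*&\lesssim\lambda^{3/4}K^{1/4}.\label{vertex}
\end{align}
If $\sigma_n$ is supported in $\{n/2\le\xi_{\min}\le2n\}$, then, summing over dyadic $n$,
\begin{equation}\label{env}
\Big\|\sum_{1\le n\le N}\sigma_n\Big\|_*\lesssim\ell\,\sup_n\|\sigma_n\|_* .
\end{equation}
\end{lemma}

\begin{proof}
We have $k_l^2=|k_iv_i+k_jv_j|^2=(k_i+k_j)^2-k_ik_j|v_i-v_j|^2$ and $|H-2k_l|\le4\max(|k_i|,|k_j|)$. This gives \eqref{res}.

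For \eqref{bern} we may assume $|\xi_1|\le n$. By the Cauchy--Schwarz inequality the integral of $f_1f_2f_3$ over the set in question is at most the geometric mean of the integrals of $f_1f_2^2$ and $f_1f_3^2$. For fixed $\xi_2$, or fixed $\xi_3$, the variable $\xi_1$ lies in a sector of area $O(n^2\theta)$. This proves \eqref{bern}.

For \eqref{vertex} decompose dyadically according to $\xi_{\min}\sim n$ and $\Theta\sim\theta$. By \eqref{res} and \eqref{bern} each piece has norm
\[
\lesssim n^{1/4}\,\frac{\lambda\,(n\theta^2)^{3/4}}{\lambda+n\theta^2}.
\]
Sum first in $\theta$ and then in $n\lesssim K$.

In \eqref{env}, one of the $f_j$ in the $n$-th term can be restricted to $|\xi_j|\sim n$. Apply the Cauchy--Schwarz inequality to the $O(\ell^2)$ values of $n$.
\end{proof}

We shall often move a scalar factor from one argument to another. Put
\[
[g]=\int|\eta|\,|\hat g(\eta)|\,d\eta,\qquad\partial_{ij}=\nabla_{\xi_i}-\nabla_{\xi_j},\qquad W=\prod_{l\ge3}\langle\e\xi_l\rangle .
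\]

\begin{lemma}\label{comm}
Let $g$ be scalar with $\hat g\in L^1$. Let $\|\sigma\|_*<\infty$, and let $\sigma$ be locally Lipschitz in the directions $\partial_{ij}$. Then
\begin{equation}\label{c1}
|T_\sigma(\dots,gu_i,\dots)-T_\sigma(\dots,gu_j,\dots)|\lesssim[g]\,\|\partial_{ij}\sigma\|_*\prod_l\|u_l\| .
\end{equation}
If $\{i,j\}=\{1,2\}$, $u_1,u_2\in H^1$ and $\|u_l\|+\e\|\nabla u_l\|\lesssim1$ for $l\ge3$, then
\begin{align}\label{c2}
T_\sigma(g\cD u_1,u_2,\dots)&+T_\sigma(u_1,g\cD u_2,\dots)=T_{i\sigma(\HH_1+\HH_2)}(gu_1,u_2,\dots)\\
&+O\Big([g]\,\big\|W^{-1}(|\sigma|+|\xi_2||\partial_{12}\sigma|)\big\|_*\|u_1\|\|u_2\|\Big).\notag
\end{align}
\end{lemma}

\begin{proof}
It suffices to prove \eqref{c1} for $g=e_\eta$, where $e_\eta(y)=e^{iy\cdot\eta}$. In this case the difference equals
\[
\int_0^1T_{\eta\cdot\partial_{ij}\sigma}(\dots,e_{t\eta}u_i,\dots,e_{(1-t)\eta}u_j,\dots)\,dt .
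\]
For \eqref{c2} write $g\cD u=\cD(gu)-(\cD g)u$ in both terms and note that $\|\nabla g\|_\infty\lesssim[g]$. Then apply the same formula to the symbol $i\sigma\HH_2$. The weight $W$ is not affected by $\partial_{12}$ and is absorbed by $u_3,\dots,u_d$.
\end{proof}

\section{Two technical Lemmas}\label{S4}

Let $P$ be the Fourier projection onto $\{|\xi|\le N\}$. We fix a time independent scalar function $g$ and put
\begin{equation}\label{g}
\cL=\partial_t+(1+g)\cD,\qquad\text{where}\quad\|\hat g\|_1\lesssim\e,\quad[g]\lesssim\e\ell^2 .
\end{equation}
We also fix a function $0<r(t)\lesssim1$. A field $u\in C^1([0,T];L^2)$ is called
\begin{align*}
\text{\emph{rough}}\quad&\text{if}\quad\|u\|+\e^3\|\nabla u\|+\ell^{-1}\|\cL u\|\lesssim r,\\
\text{\emph{tame}}\quad&\text{if}\quad\|u\|+\e\|\nabla u\|+\ell^{-1}\|\cL u\|\lesssim1 .
\end{align*}
For a tame field the term $g\cD u$ is bounded in $L^2$. For a rough field it may be very large, and we have to rely on the cancellation in \eqref{c2}. For two functions of time we write $f\equiv\tilde f$ if
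\[
f-\tilde f=\frac{dh}{dt}+O(\ell^2r^2)\qquad\text{for some }h=O(\ell\e^{-1/2}r^2).
\]

\subsection{The cubic correction}

Let $\Lambda$ be a null form. Choose a smooth even $\varphi\ge0$, supported in $\{1/2\le|x|\le2\}$, whose dyadic dilates sum to $1$ on $\R\setminus\{0\}$. In what follows $n$ and $\omega$ are dyadic numbers with
\[
1\le n\le N,\qquad\omega\ge\omega_n:=\max(\ell^{4/3}n^{-1/3},\e^2n).
\]
We define
\begin{equation}\label{m}
m=\sum_{n,\omega}m_{n,\omega},\qquad m_{n,\omega}=\sum_sm_{n,\omega,s},\qquad m_{n,\omega,s}=\varphi\Big(\frac{\xi_{\min}}n\Big)\varphi\Big(\frac{H_s}\omega\Big)\frac{\Lambda\Pi_s}{iH_s}.
\end{equation}
Let $\Sigma_{n,\omega,s}$ be the set where $n/2\le\xi_{\min}\le2n$ and $\omega/2\le|H_s|\le2\omega$, and put
\[
\theta=\min\big(1,\sqrt{\omega/n}\big),\qquad\mu_{n,\omega}=\frac\theta\omega\sum_s\mathbf 1_{\Sigma_{n,\omega,s}},\qquad\kappa=\frac{n\theta^{3/2}}\omega .
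\]
By \eqref{res} we have $\Theta\lesssim\theta$ on $\Sigma_{n,\omega,s}$. So \eqref{null} and \eqref{bern} give $|m_{n,\omega}|\lesssim\mu_{n,\omega}$ and $\|\mu_{n,\omega}\|_*\lesssim\kappa$. Note that $\kappa=(n/\omega)^{1/4}$ for $\omega\le n$ and $\kappa=n/\omega$ for $\omega\ge n$. Summing geometric series we obtain
\begin{equation}\label{sums}
\sum_\omega\kappa\lesssim\min(n^{1/3},\e^{-1/2}),\qquad\sum_\omega\frac\kappa{n\theta}\lesssim\frac1\ell,\qquad\sum_\omega\kappa\theta\lesssim1,\qquad\sum_\omega\kappa\,\omega^{3/4}\lesssim n^{3/4}.
\end{equation}

\begin{lemma}\label{cubic}
The symbol $m$ has the following properties.
\begin{enumerate}
\item[i.] $\|m\|_*\lesssim\ell\e^{-1/2}$.
\item[ii.] The function $m'=\sum_{n,\omega}(n\theta)^{-1}\mu_{n,\omega}$ satisfies $\|m'\|_*\lesssim1$, and for $\{i,j,l\}=\{1,2,3\}$
\[
|\partial_{ij}m|\lesssim m',\qquad|\xi_i||\partial_{ij}m|\lesssim|\xi_l|\,m' .
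\]
\item[iii.] Moving a scalar factor $f$ with $\|f\|_{H^2}\lesssim\ell$ from one argument of $T_m$ to another produces an error $O(\ell^2\|u_1\|\|u_2\|\|u_3\|)$.
\item[iv.] If $u_1,u_2$ are rough and $u_3$ is tame, then
\[
\int\Lambda(u_1,u_2,u_3)\,dy\equiv\sum_{j=1}^3T_m(\dots,\cL u_j,\dots).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds for $\|m\|_*$ and $\|m'\|_*$ follow from \eqref{sums} and \eqref{env}.

Let $n_{ij}=\min(|\xi_i|,|\xi_j|)$. We claim that
\begin{equation}\label{dm}
|\partial_{ij}m_{n,\omega}|\lesssim\frac{\mu_{n,\omega}}{\theta\,n_{ij}} .
\end{equation}
This is clear when the derivative falls on $\Pi_s$. It is also clear when it falls on $\xi_{\min}$, which happens only if $n_{ij}=\xi_{\min}$. When it falls on $H$ we need $|v_i-v_j|\lesssim\omega/(\theta n_{ij})$. If $n_{ij}\le2n$, this follows from $\Theta\lesssim\theta\le\omega/(\theta n)$. Otherwise $|\xi_l|\le2n$, and the identity in \eqref{res} gives
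\[
n_{ij}^2|v_i-v_j|^2\lesssim\omega(\omega+n)\lesssim\omega^2/\theta^2 .
\]
Thus \eqref{dm} holds. Since $|\xi_i|\le n_{ij}+|\xi_l|$ and $n\lesssim\min(n_{ij},|\xi_l|)$, we obtain \emph{ii}.

Claim \emph{iii} follows from \eqref{c1}, \emph{i} and \emph{ii}, because $[Pf]\lesssim\ell\|f\|_{H^2}$ and $\|f-Pf\|_\infty\lesssim N^{-1}\|f\|_{H^2}$.

We turn to \emph{iv}. By \eqref{sumD},
\begin{equation}\label{nf}
\int\Lambda\,dy+\frac d{dt}T_m=\sum_jT_m(\dots,\cL u_j,\dots)+T_{\Lambda-im\HH}-\sum_jT_m(\dots,g\cD u_j,\dots).
\end{equation}
In view of \emph{i} it remains to show that the last two terms are $O(\ell^2r^2)$.

The symbol $\Lambda-im\HH$ consists of three parts. The first is supported in $\{\xi_{\min}\le1\}$ and has norm $O(1)$. The second is supported in $\{\xi_{\min}\ge N/2\}$. By \eqref{bern} with $\theta=2$ and a dyadic decomposition, it contributes $O(N^{-1}\|\nabla u_1\|\|\nabla u_2\|\|u_3\|)=O(r^2)$. The third is a sum over $n$ of terms supported where $\xi_{\min}\sim n$ and $|H|\le2\omega_n$. By \eqref{null}, \eqref{res} and \eqref{bern} the $n$-th term has norm
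\[
\lesssim n(\omega_n/n)^{3/4}\le\ell+\e^{3/2}n .
\]
Since $W\gtrsim\langle\e n\rangle$ on its support, \eqref{env} bounds the contribution of this part by $O(\ell^2r^2)$.

For the last sum in \eqref{nf} we apply \eqref{c2} to the terms $j=1,2$, and \eqref{c1} to the arguments $(u_1,u_2,\cD u_3)$. By \emph{i} and \emph{ii} the errors are $O([g]\e^{-1}r^2)=O(\ell^2r^2)$. What remains is $T_{im\HH}(gu_1,u_2,u_3)$. By \eqref{bern} and \eqref{env} we have $\|W^{-1}m\HH\|_*\lesssim\ell/\e$, so this term is $O(\ell r^2)$.
\end{proof}

\subsection{The quartic correction}

Inserting the equations into Lemma~\ref{cubic}\,\emph{iv} produces quartic terms. Those coming from the magnetic potential and from the quadratic sources need a second correction.

\begin{lemma}\label{quartic}
Let $u_1,u_2$ be rough and let $u_3,u_4$ be tame.
\begin{enumerate}
\item[a)] If $a=P\nabla^\perp(1-\Delta)^{-1}(e\cdot u_4)$ with a constant unit vector $e$, then for $i,j\in\{1,2,3\}$
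\[
T_m(\dots,(\alpha\cdot a)u_i,\dots)-T_m(\dots,(\alpha\cdot a)u_j,\dots)\equiv0 .
\]
\item[b)] If $\Gamma$ is null, then each of the following is $\equiv0$:
\[
\e T_m(\Gamma(u_1,Pu_4),u_2,u_3),\quad\e T_m(u_1,\Gamma(u_2,Pu_4),u_3),\quad\e T_m(u_1,u_2,\Gamma(Pu_3,Pu_4)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The construction \eqref{m} commutes with permutations of the arguments, so we may omit the second expression in b). Each remaining expression is $T_\sigma(u_1,u_2,u_3,u_4)$ for some symbol $\sigma$. Put
\[
\tilde\sigma=\sigma\,(\ell W+i\HH)^{-1}=\sum_s\frac{\sigma\Pi_s}{\ell W+iH_s},\qquad R=|\xi_3|+|\xi_4|\le W/\e .
\]
We shall prove
\begin{gather}
\big\|W^{-1}(|\sigma|+|\xi_2||\partial_{12}\sigma|)\big\|_*\lesssim\ell/\e,\label{q1}\\
\|\tilde\sigma\|_*\lesssim\ell .\label{q2}
\end{gather}

\emph{First Step:} \underline{The bounds \eqref{q1} and \eqref{q2} imply the claim.}

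As in \eqref{nf},
\[
T_\sigma+\frac d{dt}T_{\tilde\sigma}=\ell\,T_{W\tilde\sigma}+\sum_jT_{\tilde\sigma}(\dots,\cL u_j,\dots)-\sum_jT_{\tilde\sigma}(\dots,g\cD u_j,\dots).
\]
By \eqref{q2} we have $T_{\tilde\sigma}=O(\ell r^2)$, and all terms on the right are $O(\ell^2r^2)$, except possibly $j=1,2$ in the last sum. To these two we apply \eqref{c2}. The main term is $O(\ell r^2)$, because $|\tilde\sigma(\HH_1+\HH_2)|\le|\sigma|+R|\tilde\sigma|$ and $\|g\|_\infty\lesssim\e$. For the error term we claim
\begin{equation}\label{dsig}
|\xi_2||\partial_{12}\tilde\sigma|\lesssim\frac{|\sigma|+|\xi_2||\partial_{12}\sigma|}\ell+\Big(1+\frac R{\ell W}\Big)|\tilde\sigma| .
\end{equation}
If $|\xi_2|\le2R$, this follows from
\[
\partial_{12}\tilde\sigma=(\partial_{12}\sigma-i\tilde\sigma\,\partial_{12}\HH)(\ell W+i\HH)^{-1}.
\]
If $|\xi_2|>2R$, then $|\xi_1|\sim|\xi_2|$ and we differentiate the sum over $s$ instead. Here $|\xi_2||\partial_{12}\Pi_s|\lesssim1$. Moreover $|\xi_2||\partial_{12}H_s|\lesssim R+|H_s|$, since $k_2(v_2-v_1)=\xi_1+\xi_2-(k_1+k_2)v_1$. This proves \eqref{dsig}. By \eqref{q1} and \eqref{q2} the error in \eqref{c2} is then $O([g]\e^{-1}r^2)=O(\ell^2r^2)$.

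\smallskip
\emph{Second Step:} \underline{Proof of \eqref{q1}.}

Let $\xi'$ denote a triple obtained from $(\xi_1,\xi_2,\xi_3)$ by adding $\xi_4$ to one entry. Integrating first with $\xi_4$ fixed, we see that
\begin{equation}\label{young}
\|f(\xi_4)\,\mu(\xi')\|_*\lesssim\|f\|\,\|\mu\|_* .
\end{equation}
In case a) we have $\hat a=\mathsf a(\xi_4)\,(e\cdot\hat u_4)$, where
\[
\mathsf a\cdot\xi_4=0,\qquad|\mathsf a|\lesssim\langle\xi_4\rangle^{-1}\mathbf 1_{\{|\xi_4|\le N\}},\qquad\|\mathsf a\|\lesssim\ell .
\]
By Lemma~\ref{cubic}\,\emph{ii}, each of the two terms of $\sigma$ contributes $O\big(|\mathsf a|(|m(\xi')|+Rm'(\xi'))\big)$ to $|\sigma|+|\xi_2||\partial_{12}\sigma|$. Now \eqref{young} gives \eqref{q1}.

In case b) the function $\e\langle\e\xi\rangle^{-1}\mathbf 1_{\{|\xi|\le N\}}$ has $L^2$-norm $O(\ell)$, so $\|W^{-1}\sigma\|_*\lesssim\ell^2\e^{-1/2}$. For the first expression $|\xi_2||\partial_{12}\sigma|\lesssim\e|\xi_3|m'(\xi')$, and for the third $|\xi_2||\partial_{12}\sigma|\lesssim\e Rm'(\xi')$. We use
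\[
\e|\xi_3|/W\le\langle\e\xi_4\rangle^{-1},\qquad\e|\xi_4|/W\le\langle\e\xi_3\rangle^{-1}.
\]
The second inequality is needed only for the third expression, in which $\xi_3$ and $\xi_4$ play the same role and both are bounded by $N$. So \eqref{young} gives \eqref{q1} again.

\smallskip
\emph{Third Step:} \underline{Proof of \eqref{q2} in case b), and for large $\xi_4$ in case a).}

Suppose that a symbol $\sigma_0$ arises by inserting into one argument of $m_{n,\omega}$ a bilinear multiplier in $(u_j,u_4)$ supported in $\{|\xi_4|\le K\}$. After choosing all signs, this multiplier is a function of the triple $(\xi_j,\xi_4,-\xi_j-\xi_4)$, whose last velocity is that of the intermediate wave. Denote by $H'$ and $\Theta'$ the quantities belonging to this triple, and assume that the multiplier is $O(\Theta')$. The phase $H$ of the four waves differs from $H'$ by at most $2\omega$. Hence
\[
\frac\lambda{\lambda+|H|}\lesssim\frac{\lambda+\omega}{\lambda+\omega+|H'|}.
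\]
By \eqref{vertex} and duality in the intermediate variable,
\begin{equation}\label{compose}
\Big\|\sum_s\frac{|\sigma_0\Pi_s|}{\lambda+|H_s|}\Big\|_*\lesssim\lambda^{-1}\kappa\,(\lambda+\omega)^{3/4}K^{1/4}.
\end{equation}

In case b) we decompose according to $n$, $\omega$ and $\langle\xi_4\rangle\sim K$. On each piece $W\gtrsim W_0:=1+\e\max(n,K)$. By \eqref{null} we may use \eqref{compose} with $\lambda=\ell W_0$. Together with \eqref{sums} this gives
\[
\|\tilde\sigma\|_*\lesssim\sum_{n,K}\Big(\frac{\e\,n^{3/4}K^{1/4}}{\ell W_0}+\e^{1/2}\Big(\frac K{W_0}\Big)^{1/4}\Big)\lesssim\frac1\ell\sum_{n,K}\frac{n^{3/4}K^{1/4}}{\max(n,K)}+\e^{1/4}\ell^4\lesssim\ell .
\]

In case a) we only use $W\ge1$. For each $n$ consider the part where $|\xi_4|>n/8$, and treat the two terms separately. By \eqref{PiPi} with $v=v_4$ and $\mathsf a\cdot v_4=0$, the inserted multiplier is $O(\Theta'/K)$ for $|\xi_4|\sim K$. So \eqref{compose} with $\lambda=\ell$ and \eqref{sums} bound this part by
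\[
\frac1\ell\sum_{n,\omega}\kappa\,(\ell+\omega)^{3/4}n^{-3/4}\lesssim\frac1\ell\sum_n\big(\ell^{3/4}n^{-5/12}+1\big)\lesssim\ell .
\]

\emph{Fourth Step:} \underline{Proof of \eqref{q2} for small $\xi_4$ in case a).}

Here the two terms have to be taken together. Since we only use $W\ge1$, we may assume $(i,j)=(1,3)$. Fix $n$, $\omega$ and the four signs, and let $H$ be the phase of the four waves. Write $\eta=\xi_4$ and $K=|\eta|\le n/8$, and put
\[
\xi(t)=(\xi_1+(1-t)\eta,\ \xi_2,\ \xi_3+t\eta),\qquad0\le t\le1 .
\]
The two terms contain $m_{n,\omega}(\xi(0))$ and $m_{n,\omega}(\xi(1))$. Unless both vanish, all entries of $\xi(t)$ have length at least $3n/8$. We claim that their joint contribution to $|\sigma\Pi_s|$ is
\begin{equation}\label{key}
\lesssim|\mathsf a|\Big(\frac{|H|}{n\theta}+\theta\Big)\big(\mu_{n,\omega}(\xi(0))+\mu_{n,\omega}(\xi(1))\big).
\end{equation}

Consider first the terms in which the sign attached to $\xi_1+\eta$ is $-s_1$, or the sign attached to $\xi_3+\eta$ is $-s_3$. For these $|H'|\ge n/2$, so $n\lesssim\min(n,|H|+\omega)\le|H|+n\theta^2$. The first bracket in \eqref{key} is then $\gtrsim1$, and there is nothing to prove.

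The remaining terms contain $\mathsf m(0)$ and $\mathsf m(1)$, where $\mathsf m(t)=m_{n,\omega,(s_1,s_2,s_3)}(\xi(t))$. By symmetry we may assume that $\xi(0)$ lies in $\Sigma=\Sigma_{n,\omega,(s_1,s_2,s_3)}$. Let $v_1(t),v_2,v_3(t)$ be the velocities of $\xi(t)$, and put
\[
\vartheta=|v_4-v_2|+\theta .
\]
The products $\xi_l(t)\wedge\eta$ do not depend on $t$, and at $t=0$ they are $O(|\xi_l(0)|K\vartheta)$. Hence for $l=1,3$
\[
|\dot v_l(t)|\lesssim K\vartheta/n,\qquad|v_l(t)-v_2|\lesssim\theta+K\vartheta/n .
\]
In each of the two terms, $\alpha\cdot\mathsf a$ stands between the projections $\Pi(v_l(0))$ and $\Pi(v_l(1))$. By \eqref{PiPi} we may replace it by the scalar $\mathsf a\cdot v_2$, with an error $O(|\mathsf a|(\theta+K\vartheta/n))$. Since $\mathsf a\cdot v_4=0$ we have $|\mathsf a\cdot v_2|\le|\mathsf a|\vartheta$. The contribution is therefore
\begin{equation}\label{key2}
\lesssim|\mathsf a|\,\vartheta\,|\mathsf m(0)-\mathsf m(1)|+|\mathsf a|\,\frac\theta\omega\Big(\theta+\frac{K\vartheta}n\Big).
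\end{equation}
Whenever $\xi(t)\in\Sigma$, the phase of $\xi(t)$ has a derivative of modulus
\[
|(v_3(t)-v_1(t))\cdot\eta|=\frac K2\,\big||v_1(t)-v_4|^2-|v_3(t)-v_4|^2\big|\lesssim K\theta\vartheta\le\omega\,\frac{K\vartheta}{n\theta}.
\]
Also $|\dot\xi_{\min}|\le K$. Together with the bound for $\dot v_l$ this gives $|\dot{\mathsf m}|\lesssim\frac\theta\omega\cdot\frac{K\vartheta}{n\theta}$. So \eqref{key2} is
\[
\lesssim|\mathsf a|\,\frac\theta\omega\Big(\frac{K\vartheta^2}{n\theta}+\theta\Big).
\]
The angle $\vartheta$ appears squared, and this is exactly what the oscillation in time controls. Indeed \eqref{res}, applied to the triple $(\xi_1,\eta,-\xi_1-\eta)$, gives $K|v_4-v_1(0)|^2\lesssim|H|+\omega$. Hence
\[
K\vartheta^2\lesssim\min(n,|H|+\omega)\le|H|+n\theta^2,
\]
and \eqref{key} follows.

We divide \eqref{key} by $\ell+|H|$ and sum. By \eqref{young}, \eqref{env} and \eqref{sums} the resulting norm is
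\[
\lesssim\|\mathsf a\|\,\Big\|\sum_{n,\omega}\Big(\frac1{n\theta}+\frac\theta\ell\Big)\mu_{n,\omega}\Big\|_*\lesssim\ell .
\]
This completes the proof of \eqref{q2}.
\end{proof}

\section{Long-time existence}\label{S5}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{short} there is a unique smooth solution on a maximal interval $[0,T_*)$. In the first four steps we assume \eqref{hyp}, with $\e$ small, and work in the rescaled variables. The aim is the estimate
\begin{equation}\label{goal}
\cE_\e(t_0+\e T)\le\cE_\e(t_0)+C_1\big(\ell\e^{1/2}+\ell^2\e T\big).
\end{equation}

\emph{First Step:} \underline{The second time derivatives.}

For small $\e$ the discs $\DD_8(p)$ of the various charts cover $\bar\Omega_\e$. Thus \eqref{sup} gives
\begin{equation}\label{supU}
\e\|U_0\|_{L^\infty(\Omega_\e)}\lesssim\ell .
\end{equation}
We use \eqref{e2} and the structure of $\Gamma_1$, together with \eqref{GN} and \eqref{H1}. Apart from $R_2$, the right-hand side of the equation for $\psi_2$ has norm $O(\ell)$. For $X_2$ it has norm
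\[
\lesssim\ell\|\psi_2\|+\e\|\psi_1\|_4^2+\ell\lesssim\ell/\e .
\]
Since $\|\psi_2\|\le\e^{-1}$ and $\|X_2\|\le\e^{-2}$, Lemma~\ref{bdry} yields
\begin{equation}\label{top}
\frac d{dt}\big(\e^2\|\psi_2\|^2+\e^4\|X_2\|^2\big)\lesssim\e\ell .
\end{equation}

\emph{Second Step:} \underline{Reduction to a cubic integral in one chart.}

By \eqref{ibp}, \eqref{e0} and \eqref{e1}, the derivative of $\|X_0\|^2+\|U_1\|^2$ is a finite sum of terms
\[
\e\int_{\Omega_\e}\mathbf\Lambda(U_i,U_k,U_0)\,dx,\qquad i,k\in\{0,1\},
\]
where $\mathbf\Lambda$ is a null form on $\R^2\otimes Z$ invariant under $G$ and $O(2)$. We take a fixed partition of unity on $\bar\Omega$ subordinate to the charts. We absorb into it the Jacobian and, for a doubled chart, a factor $1/2$. By \eqref{En} and \eqref{top}, estimate \eqref{goal} will follow from
\begin{equation}\label{goal2}
\Big|\int_0^T\!\!\int_{\R^2}\Psi\,\mathbf\Lambda(U_i,U_k,U_0)\,dy\,dt\Big|\lesssim\ell\e^{-1/2}+\ell^2T .
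\end{equation}
Here $|\Psi|\lesssim1$, $|\nabla\Psi|\lesssim\e$, and the support of $\Psi$ has distance $\gtrsim1/\e$ from the complement of the chart.

Expand $\mathbf\Lambda$ in a basis of the null forms on $\R^2$. The coefficients are $G$-invariant trilinear forms on $Z$. So we may assume $\mathbf\Lambda=\Lambda\otimes\mathsf t$, with $\Lambda$ null and $\mathsf t$ invariant. With $m$ as in \eqref{m}, we define for fields with values in $\R^2\otimes Z$
\[
\cN(u_1,u_2,u_3)=\sum_{l_1,l_2,l_3}\mathsf t_{l_1l_2l_3}\,T_m(u_1^{l_1},u_2^{l_2},u_3^{l_3}),
\]
where superscripts denote components. Finally let $\phi_p=\phi(\cdot-p)$, $p\in\mathbb Z^2$, be a smooth partition of unity with $\phi_p$ supported in $\DD_1(p)$. We only consider those $p$ for which $\DD_1(p)$ meets the support of $\Psi$.

\smallskip
\emph{Third Step:} \underline{The cubic integral in one disc.}

Fix $p$, let $r=r_p$, and use the gauge of Lemma~\ref{coulomb} on $\DD_{10}(p)$. We apply Section~\ref{S4} with the time variable $c(p)t$, which does not affect the meaning of $\equiv$.

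The function $g_0=\zeta_5(c/c(p)-1)$ is continuous, and it is smooth on both closed half planes $\{\pm y_2\ge0\}$ with all derivatives $O(\e)$. Hence $\partial_1^j\partial_2^lg_0$ is a measure of mass $O(\e)$ for $j\le3$, $l\le2$, and
\[
|\hat g_0(\eta)|\lesssim\e\langle\eta_1\rangle^{-3}\langle\eta_2\rangle^{-2}.
\]
So $g=Pg_0$ satisfies \eqref{g}, and $\|g-g_0\|_\infty\lesssim\e/N$.

By \eqref{e0}, \eqref{e1}, \eqref{chart} and Lemma~\ref{local}, the components of $\zeta_4U_0$ and $\zeta_4U_1$ are rough. Those of $\phi_p\Psi U_0$, $\zeta_5U_0$, $\zeta_5c^{-2}X_0$ and $(b,0)^T$ are tame. Since $B$ is a linear combination of entries of $X_0$, it follows from \eqref{a} that each $\g$-component of $Pa$ is a sum of fields of the form considered in Lemma~\ref{quartic}\,a). Put $a_0=\zeta_5A_0/c(p)$, so that $\|a_0\|_{H^2}\lesssim\ell$.

Let $\zeta$ be $\zeta_4$ or $\phi_p\Psi$, and let $j\in\{0,1\}$. Then
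\begin{equation}\label{loceq}
\cL(\zeta U_j)=-(a_0+\alpha\cdot Pa)\,\zeta U_j+\e\sum\Gamma\big(\zeta U_{j'},P(\zeta_5U_0)\big)+(\cD\zeta)U_j+f,\qquad\|f\|\lesssim\e\ell r .
\end{equation}
The sum is finite, $j'\le j$, and each $\Gamma$ is a bounded constant multiple of $\Gamma_1$ or $\Gamma_2$. The remainder $f$ collects $R_j$, the terms $g_0(\alpha\cdot A)\zeta U_j$, $g_0(\cD\zeta)U_j$ and $(g-g_0)\cD(\zeta U_j)$, and the errors made by inserting $P$. The latter are $O(\e r)$, because $\|u-Pu\|_4\lesssim\e^4\|u\|_{H^1}$ and $\|\zeta U_j\|_4\lesssim\e^{-3}r$. For the same reason, when $j=0$ we may also insert $P$ in the first argument of $\Gamma$.

We apply Lemma~\ref{cubic}\,\emph{iv} to $u_1=\zeta_4U_i$, $u_2=\zeta_4U_k$, $u_3=\phi_p\Psi U_0$ and go through the terms of \eqref{loceq}.

a) The remainders $f$ and the term $\phi_p(\cD\Psi)U_0$ contribute $O(r^2)$ by Lemma~\ref{cubic}\,\emph{i}.

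b) The terms containing $\Gamma$ are $\equiv0$ by Lemma~\ref{quartic}\,b).

c) Expand $a_0$ and $a$ in a basis of $\g$. By Lemma~\ref{cubic}\,\emph{iii} and Lemma~\ref{quartic}\,a), the coefficients of $a_0$ and of $\alpha\cdot Pa$ can be moved to the third argument. After that the three terms cancel, since for $Y\in\g$
\[
\mathsf t(Y\cdot,\cdot,\cdot)+\mathsf t(\cdot,Y\cdot,\cdot)+\mathsf t(\cdot,\cdot,Y\cdot)=0 .
\]

d) In the terms $(\cD\zeta_4)U_j=(\cD\zeta_4)\zeta_5U_j$ we move $\nabla\zeta_4$ to the third argument, where it annihilates $\phi_p$.

Only one term is left:
\begin{equation}\label{flux}
\int\phi_p\Psi\,\mathbf\Lambda(U_i,U_k,U_0)\,dy\equiv\mathcal F_p:=\cN\big(\zeta_4U_i,\ \zeta_4U_k,\ \Psi(\cD\phi_p)U_0\big).
\end{equation}

\emph{Fourth Step:} \underline{Summation over the discs.}

The terms $\mathcal F_p$ may be large and are computed in different gauges. We show that they cancel in the sum. Write
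\[
\Psi(\cD\phi_p)U_0=\sum_qY_{pq},\qquad Y_{pq}=\phi_q\Psi(\cD\phi_p)U_0,
\]
where only $|p-q|<2$ occurs. Let $\chi_q$ be the cut-off function $\zeta_1$ centred at $q$. Then $Y_{pq}=\chi_q^2Y_{pq}$, and $\chi_q$ is supported in $\DD_4(p)$. Using Lemma~\ref{cubic}\,\emph{iii} twice we get
\begin{equation}\label{glue}
\mathcal F_p=\sum_q\cN(\chi_qU_i,\chi_qU_k,Y_{pq})+O(\ell^2r_p^2),
\end{equation}
with all fields in the gauge belonging to $p$.

On $\DD_3(q)$ the gauges belonging to $p$ and $q$ differ by a $G$-valued map $\gamma$ with $\nabla\gamma=\gamma A^{(q)}-A^{(p)}\gamma$. So the entries of $\gamma$, acting on $Z$, are bounded in $H^2(\DD_3(q))$. We multiply them by a cut-off function equal to $1$ on $\DD_2(q)$, and move them to the third argument by Lemma~\ref{cubic}\,\emph{iii}. There they disappear, because $\mathsf t(\gamma\cdot,\gamma\cdot,\gamma\cdot)=\mathsf t$ pointwise. Hence \eqref{glue} remains true if the $q$-th term is computed in the gauge belonging to $q$.

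Now we can sum over $p$. Since $\sum_pY_{pq}=0$, we obtain $\sum_p\mathcal F_p=O(\ell^2)$ from \eqref{rp}. Summing \eqref{flux}, integrating in time and using \eqref{rp} once more gives \eqref{goal2}. This proves \eqref{goal}.

\smallskip
\emph{Fifth Step:} \underline{Iteration over the scales.}

We return to the original variables. By \eqref{goal} and a continuity argument there are $\e_*>0$ and $c_*>0$ such that, for $\e\le\e_*$ and $t_0<T_*$,
\[
\cE_\e(t_0)\le\frac\delta4\quad\Longrightarrow\quad\cE_\e(t)\le\delta\quad\text{for }t_0\le t\le t_0+\frac{c_*}{\log(1/\e)},\ t<T_* .
\]
Choose $\e_0\le\e_*$ with $\cE_{\e_0}(0)\le\delta/4$, and put
\[
\e_j=2^{-j}\e_0,\qquad t_j=\sum_{l<j}\frac{c_*}{\log(1/\e_l)}\ \ge\ c_*\log\frac{\log(1/\e_j)}{\log(1/\e_0)} .
\]
In particular $t_j\to\infty$. Since $\cE_{\e/2}\le\cE_\e/4$, induction gives $\cE_{\e_j}\le\delta$ on $[t_j,t_{j+1}]\cap[0,T_*)$. For $t$ in this set, \eqref{supU} and the lower bound for $t_j$ yield
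\[
|E|+|B|+|\psi|\lesssim\e_j^{-4},\qquad\log(1/\e_j)\le e^{t/c_*}\log(1/\e_0).
\]
This is the bound stated in the theorem, on $[0,T_*)$. By Lemma~\ref{short} it excludes $T_*<\infty$.
\end{proof}

\appendix

\section{Compatibility conditions and short-time existence}\label{AppLoc}

In the gauge $A_0=0$ we regard $Y=(A,E,B,\psi)$ as the unknown. The evolution equations in \eqref{ymd}, the Bianchi identity and $\partial_tA=E$ form a system
\begin{equation}\label{semi}
\partial_tY=(0,\nabla^\perp B,\curl E,-\cD\psi)+\mathcal Q(Y),
\end{equation}
where $\mathcal Q$ is a quadratic polynomial with $\mathcal Q(0)=0$. The initial value of $B$ is the curvature of the initial connection. The system determines all time derivatives of $Y$ at $t=0$ from the data. The \emph{compatibility conditions} require that
\[
\partial_t^jB=0,\qquad(\alpha\cdot\tau)\partial_t^j\psi=\partial_t^j\psi\qquad\text{on }\{0\}\times\partial\Omega\text{ for all }j\ge0 .
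\]
They are necessary for smoothness up to $t=0$, and they hold for all data with compact support in $\Omega$. For an example with $\varrho=0$ take $G=SU(2)$, $V=\mathbb C^2$, $E=0$ and $\psi=f(e_1\otimes e_1+e_2\otimes e_2)$, with arbitrary $A$ and $f$ in $C_c^\infty(\Omega)$. Here $J_0=0$.

\begin{lemma}\label{short}
Under the assumptions of Theorem~\ref{main} there is a unique smooth solution with $A_0=0$ on a maximal interval $[0,T_*)$. If $T_*<\infty$, then $|E|+|B|+|\psi|$ is unbounded.
\end{lemma}

\begin{proof}
The argument follows the usual lines, compare \cite{RM}. Consider first \eqref{semi} with $\mathcal Q(Y)$ replaced by a given smooth $f$, with the boundary conditions $B=0$, $(\alpha\cdot\tau)\psi=\psi$, and with compatible data. The spatial operator is skew-adjoint. For the Maxwell part its domain is $H(\curl)\times H_0^1$. For the Dirac part it consists of the $H^1$-spinors satisfying the boundary condition, by \cite{BFSV}. So all time derivatives of the solution exist and obey the $L^2$ energy inequality.

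The equations express $\nabla B$, $\curl E$ and $\cD\psi$ through $\partial_tY$ and $f$. Moreover $E$ has the same divergence and the same normal trace as $E(0)+\int_0^tf_E$, where $f_E$ is the $E$-part of $f$. Elliptic regularity for the div-curl system and for the Dirac boundary problem therefore shows that $Y$ is smooth. With $|Y|_k=\sum_{j\le k}\|\partial_t^jY\|_{H^{k-j}}$ it also gives
\[
|Y(t)|_k\le C_k\Big(|Y(0)|_k+\int_0^t|f|_k\,dt'\Big).
\]
By the Leibniz rule and Ladyzhenskaya's inequality,
\begin{equation}\label{tame}
|\mathcal Q(Y)|_k\le C_k\big(1+\|Y\|_\infty+|Y|_{k-1}\big)|Y|_k\qquad\text{for }k\ge1 .
\end{equation}
We run the Picard iteration starting from a smooth function with the prescribed Taylor series at $t=0$. All iterates have this Taylor series, so each linear problem is compatible. As $|\cdot|_2$ is an algebra norm, the iteration converges in this norm on a short interval. By \eqref{tame} and induction on $k$, it is bounded there in all higher norms. Uniqueness follows from the $L^2$ energy inequality.

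The Dirac equation implies $D_0J_0+D_1J_1+D_2J_2=0$. Then \eqref{semi} shows that $B-F_{12}$ and $D_1E_1+D_2E_2+J_0$ do not depend on $t$. On the boundary $\partial_t(\nu\cdot E)=0$, since $B=0$ and $\nu\cdot J=0$ there. Thus we have a solution of \eqref{ymd}, \eqref{bc}.

Suppose that $T_*<\infty$ and that $E,B,\psi$ are bounded. Then $A$ is bounded as well. By \eqref{tame}, Gronwall's Lemma and induction, all the norms $|Y|_k$ are bounded. The solution extends smoothly to $t=T_*$ with compatible values, and hence beyond $T_*$, which is a contradiction.
\end{proof}

\section{Proof of Lemma~\ref{coulomb}}\label{AppG}

We regard $G$ as a group of unitary matrices. Uhlenbeck's theorem \cite{Uhl} states that an $H^1$-connection on a disc with sufficiently small $\|F_{12}\|$ is equivalent, by an $H^2$ gauge transformation, to one with
\[
\dv A=0,\qquad\nu\cdot A=0\text{ on the boundary},\qquad\|A\|_{H^1}\le C\|F_{12}\| .
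\]
A small representative satisfying the first two conditions is unique up to a constant transformation. Indeed, let $A,A'$ be two of them with $\nabla\gamma=\gamma A-A'\gamma$, and let $\bar\gamma$ be the mean value of $\gamma$. Since $A$ and $A'$ are orthogonal to gradients,
\[
\|\nabla\gamma\|^2=\int\big\langle\nabla\gamma,(\gamma-\bar\gamma)A-A'(\gamma-\bar\gamma)\big\rangle\lesssim(\|A\|_4+\|A'\|_4)\|\nabla\gamma\|^2,
\]
so $\nabla\gamma=0$.

The linearisation of the two gauge conditions is a small perturbation of the Neumann problem. It is therefore invertible on $H^2$-functions of mean zero. By the implicit function theorem the transformation can be chosen smooth in $t$ near any given time. By uniqueness, two such choices differ by a smooth function of $t$ alone. So they can be joined to a smooth family on $[0,T]$. After a further transformation depending only on $t$, found by solving an ordinary differential equation in $G$, the component $A_0$ has mean zero.

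In $F_{0j}=\partial_tA_j-\partial_jA_0+[A_0,A_j]$ the fields $\partial_tA$ and $\nabla A_0$ are orthogonal in $L^2$. Thus
\[
\|\partial_tA\|+\|\nabla A_0\|\lesssim\|F\|+\|A\|_4\|A_0\|_4\lesssim\delta_0+\delta_0\|\nabla A_0\|,
\]
and the claim follows if $\delta_0$ is small. \qed

\end{document}
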